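\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\ii}{\textup{i}}
\newcommand{\mcl}{\mathcal L}
\newcommand{\mcf}{\mathcal F}
\newcommand{\mcv}{\mathcal V}
\newcommand{\mca}{\mathcal A}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{A measurement-induced localization transition for a quantum particle on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article concerns a quantum particle hopping on $\Z^d$ while the occupation of every site is monitored at rate $\gamma$. Averaged over the measurement outcomes, the particle diffuses for every $\gamma$. I prove that the state conditioned on the outcomes has two phases when $d\geq3$. For small $\gamma$ a single trajectory spreads to a Gaussian and mixed states stay mixed forever. For large $\gamma$ it stays exponentially localized around a moving center and purifies exponentially fast. For $d=1,2$ the second behavior occurs at every $\gamma>0$.
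\end{abstract}

\section{Introduction}

A Lindblad equation describes an open quantum system whose environment is left unobserved. If the environment is a measuring device and its output is kept, the state conditioned on that output is a random process, called a quantum trajectory~\cite{BG}. The Lindblad equation only gives the mean of this process. In finite dimension the long-time theory of trajectories is well developed: they become pure unless there are subspaces on which the measurement gives no information~\cite{MK,BFPP}. Similarly, a free particle in the continuum collapses to a Gaussian packet when its position operator is monitored, however weakly~\cite{BDK}.

Extended systems watched by local detectors are expected to behave differently. The physics literature predicts sharp transitions as the measurement rate varies~\cite{LCF,SRN}, and one of their signatures is whether a mixed state purifies~\cite{GH}. There are exact solutions in special geometries such as trees~\cite{FNS}. For Hamiltonian models on $\Z^d$ the evidence is mostly numerical or field-theoretic. Perhaps the simplest such model is a single tight-binding particle with a detector at each site. Jin and Martin~\cite{JM2} studied it by simulations and a one-loop renormalization group calculation. They proposed that for $d>1$ the wave function passes from a delocalized to a localized phase as the rate increases. The classical counterpart, a random walk observed through noise, is treated in~\cite{JM1,KL}. I know of no proof of the quantum transition in any dimension.

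In this article, I prove that the two phases exist for $d\geq3$. I also prove that for $d\leq2$ the particle is localized at every positive rate, so that the proposed transition does not occur on the infinite planar lattice. For all $d$ and $\gamma$, I show that three properties are equivalent: the presence of the particle can be decided from the record, the inverse participation ratio fails to be integrable in time, and every initial state purifies.

The tool comes from Clark's proof of diffusion for a quantum linear Boltzmann equation~\cite{Clark}. A translation-covariant Lindblad dynamics splits into fibers labeled by a wave vector $k$. The fiber $k=0$ is a classical Markov process with a spectral gap, and the nearby fibers are controlled by perturbation theory. This method and related ones give diffusion of the \emph{averaged} state in~\cite{CDM,KS,HKOS}. Here the fibers are applied to the fluctuations of a single trajectory around that average. I also borrow several ideas from the theory of directed polymers, which are identified in Sect.~\ref{SecPolymer}.

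Section~\ref{SecModel} contains the model, the theorems, and a discussion. The trajectories are constructed in Sect.~\ref{SecCons} and the fibers are analyzed in Sect.~\ref{SecFiber}. Section~\ref{SecWeak} treats weak monitoring for $d\geq3$, and Sects.~\ref{SecTest}--\ref{SecLyap} prove localization. The theorems are deduced in Sect.~\ref{SecProof}.

\section{Model, results, and discussion}\label{SecModel}

\subsection{The model and the main theorems}

The Hilbert space is $\ell^2(\Z^d)$, and the Hamiltonian is the nearest-neighbor hopping $(H\psi)(x)=\sum_{y\sim x}\psi(y)$. Let $n_x$ be the projection onto the site $x$. For a rate $\gamma>0$, define
\[
\mcl(\rho)=-\ii[H,\rho]+\gamma\Big(\sum_x n_x\rho\,n_x-\rho\Big).
\]
The conditioned density matrix $\rho_t$, with $\rho_0=\rho$, and the detector signals $Y_x$ satisfy the It\^o equations
\begin{align}
d\rho_t&=\mcl(\rho_t)\,dt+\sqrt\gamma\sum_x\big(\{n_x,\rho_t\}-2\mu_t(x)\rho_t\big)\,dW_x(t),\label{SME}\\
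dY_x(t)&=2\sqrt\gamma\,\mu_t(x)\,dt+dW_x(t).\label{Record}
\end{align}
Here $\mu_t(x)=\rho_t(x,x)$ is the position distribution, and the $W_x$ are independent standard Brownian motions. Pure states remain pure under~(\ref{SME}).

Let $\PP_\rho$ be the law of the record $(Y_x(t))_{x\in\Z^d,\,t\geq0}$. It is the law prescribed by Born's rule, and $\E_\rho$ denotes its expectation. Let $\Q$ be the law of the record for an empty lattice, under which the $Y_x$ are independent Brownian motions. The inverse participation ratio and the linear entropy are
\[
I_t=\sum_x\mu_t(x)^2,\qquad S_t=1-\Tr[\rho_t^2].
\]
For lattice vectors, $|x|$ is the maximum norm. Set $D=2/\gamma$.

\begin{theorem}\label{ThmDich}
Fix $d\geq1$ and $\gamma>0$. Exactly one of the following alternatives holds.
\begin{enumerate}
\item[\textup{(D)}] For every $\rho$, the law $\PP_\rho$ is absolutely continuous with respect to $\Q$, and $\int_0^\infty I_t\,dt<\infty$ almost surely. For every $\rho$ and every bounded continuous $f$,
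\begin{equation}\label{CLT}
\sum_xf(t^{-\frac12}x)\,\mu_t(x)\longrightarrow\int_{\R^d}f(y)\,\frac{e^{-|y|_2^2/4D}}{(4\pi D)^{d/2}}\,dy\qquad\text{in $\PP_\rho$-probability.}
\end{equation}
For some $\rho$, the event $\lim_{t\to\infty}S_t>0$ has positive probability.
\item[\textup{(L)}] For every $\rho$, the laws $\PP_\rho$ and $\Q$ are mutually singular, and $\PP_\rho$-almost surely $\int_0^\infty I_t\,dt=\infty$ and $S_t\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ThmMain}\text{ }
\begin{enumerate}
\item Let $d\geq3$. There is a $\gamma_d>0$ such that \textup{(D)} holds for $\gamma<\gamma_d$. For these rates, $\lim_{t\to\infty}S_t>0$ almost surely whenever $S_0>0$.
\item Let $d\leq2$ and $\gamma>0$, or let $d\geq3$ and $\gamma>4d$. Then \textup{(L)} holds. There is a $c=c(d,\gamma)>0$ such that for every $\rho$, almost surely,
\begin{equation}\label{Rates}
\liminf_{t\to\infty}\frac1t\int_0^tI_s\,ds\geq c,\qquad\limsup_{t\to\infty}\frac1t\log S_t\leq-2\gamma c.
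\end{equation}
If $\rho$ is supported on finitely many sites, then also
\begin{equation}\label{Width}
\sup_{t\geq0}\ \E_\rho\sum_{x,y}e^{c|x-y|}\sqrt{\mu_t(x)\mu_t(y)}<\infty.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Discussion}

\subsubsection{The two phases}

The averaged distribution $\E_\rho\mu_t$ converges under diffusive scaling to the Gaussian in~(\ref{CLT}) for every $\gamma$, by Prop.~\ref{PropSmall} below. It therefore shows no sign of the transition. In case (D), a single trajectory already has the Gaussian profile. Under~(\ref{Width}), the packet has a width of order one at all times, and the Gaussian is the limit law of its center.

If $\rho$ is mixed because the particle is entangled with a reference system, then $S_t$ measures the entanglement that remains. For $d\geq3$, weak monitoring never removes all of it, although every site is watched forever.

For $d=2$, localization comes from a logarithmic divergence, and the length scale produced by the proof is enormous when $\gamma$ is small. A simulation on a finite box could plausibly show a crossover there. I do not prove monotonicity in $\gamma$. Thus for $d\geq3$ the uniqueness of the critical rate remains open, and for $\gamma_d\leq\gamma\leq4d$ only Thm.~\ref{ThmDich} applies. Nothing is claimed about systems with a positive density of particles.

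\subsubsection{Comparison with directed polymers}\label{SecPolymer}

The likelihood $Z_t$ of the record is analogous to the normalized partition function of a directed polymer, and (D) and (L) correspond to weak and strong disorder. The second moment method in high dimension goes back to~\cite{IS,Bolt}. The criterion in terms of $\int I_t\,dt$ is due to~\cite{CH,CSY}, and the central limit theorem throughout weak disorder to~\cite{CY}. Coarse-grained fractional moments were used for $d=1$ in~\cite{CV}. The quadratic statistic that I use for $d=2$ is modeled on Lacoin's~\cite{Lacoin}.

Those arguments rely on a positive measure on paths. In the present model the paths carry phases, $Z_t$ is the squared norm of a sum over paths, and there is no hidden classical position. Interference also changes the size of the terms. For small $\gamma$ a pure trajectory develops speckle, so the fluctuations of $\mu_t(x)$ are not small compared with its mean.

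\subsubsection{Remarks on the proof strategy}

The fiber decomposition is used in four ways. Ergodicity of the fiber $k=0$ gives the zero--one law behind Thm.~\ref{ThmDich}. The fibers near $k=0$ control the martingale that separates a trajectory from its average, which gives~(\ref{CLT}). For $d\geq3$, an estimate on all fibers bounds the fluctuations of $\mu_t$ after it has been smoothed over one free flight, and Burkholder's inequality absorbs the speckle. For $d\leq2$, the fibers near $k=0$ give the time correlations of the record. These yield a statistical test that locates the particle, and the test yields a Lyapunov function for the width of the packet.

\section{Construction of the trajectories}\label{SecCons}

I use the standard linear formulation~\cite{BG}. Let $\mcf_t$ be the filtration of the coordinate processes $Y_x$ on the space of continuous records. Write $\rho=\Tr_{\mathcal K}|\phi\rangle\langle\phi|$ for a unit vector $\phi\in\ell^2(\Z^d;\mathcal K)$, where $\mathcal K$ is an auxiliary Hilbert space. Under $\Q$, consider
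\begin{equation}\label{Linear}
d\phi_t=\Big(-\ii H-\frac\gamma2\Big)\phi_t\,dt+\sqrt\gamma\sum_xn_x\phi_t\,dY_x(t),\qquad\phi_0=\phi.
\end{equation}
Since $\sum_x\|n_x\phi\|^2=\|\phi\|^2$, the coefficients are globally Lipschitz. By~\cite[Ch.~7]{DZ} there is a unique solution $\phi_t=K_t\phi$. It is linear in $\phi$, Markovian, and has moments of all orders. Put
\[
\sigma_t=\Tr_{\mathcal K}|\phi_t\rangle\langle\phi_t|,\qquad Z_t=Z^\rho_t=\Tr[\sigma_t],\qquad\rho_t=\sigma_t/Z_t.
\]
Both $\sigma_t$ and $Z_t$ are affine functions of $\rho$. It\^o's formula gives
\begin{equation}\label{Sigma}
d\sigma_t=\mcl(\sigma_t)dt+\sqrt\gamma\sum_x\{n_x,\sigma_t\}dY_x,\qquad dZ_t=2\sqrt\gamma\,Z_t\sum_x\mu_t(x)\,dY_x.
\end{equation}
Since $I_t\leq1$, the process $Z_t$ is a strictly positive martingale with mean one. Define $\PP_\rho$ to have density $Z_t$ with respect to $\Q$ on each $\mcf_t$. By Girsanov's theorem, the $W_x$ defined by~(\ref{Record}) are independent Brownian motions under $\PP_\rho$, and $\rho_t$ solves~(\ref{SME}). Conditionally on $\mcf_T$, the increments of the record after time $T$ have law $\PP_{\rho_T}$. Also,
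\begin{equation}\label{LogZ}
\log Z_t=2\sqrt\gamma\sum_x\int_0^t\mu_s(x)\,dW_x(s)+2\gamma\int_0^tI_s\,ds.
\end{equation}
I will often use that a continuous local martingale converges exactly where its bracket stays finite, and is negligible compared with its bracket elsewhere.

Write $\Phi_t=e^{t\mcl}$ and $\bar\rho_t=\Phi_t(\rho)=\EQ\sigma_t=\E_\rho\rho_t$, and let $\bar\mu_t$ be the diagonal of $\bar\rho_t$. For bounded $F$, apply It\^o's formula to $s\mapsto\Tr[\Phi^*_{t-s}(F)\sigma_s]$. The result is
\begin{equation}\label{Duhamel}
\Tr[F\sigma_t]=\Tr[\Phi_t^*(F)\rho]+\sqrt\gamma\sum_y\int_0^t\Tr\big[\Phi^*_{t-s}(F)\{n_y,\sigma_s\}\big]\,dY_y(s).
\end{equation}

For a nearest-neighbor path $\omega:[0,t]\to\Z^d$, let $|\omega|$ be its number of jumps. Let $d\omega$ be counting measure on the sequence of visited sites times Lebesgue measure on the ordered jump times.

\begin{lemma}\label{LemPaths}\text{ }
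\begin{enumerate}
\item The kernel of $K_t$ is
\[
K_t(x,y)=\int_{\omega:y\to x}(-\ii)^{|\omega|}e_\omega\,d\omega,\qquad e_\omega=\exp\Big(\sqrt\gamma\int_0^tdY_{\omega(s)}(s)-\gamma t\Big).
\]
For $q\geq1$, $\|e_\omega\|_{L^q(\Q)}=e^{(q/2-1)\gamma t}$ and $\|K_t(x,y)\|_{L^q(\Q)}\leq e^{(q/2-1)\gamma t}e^{tH}(x,y)$.
\item For every $\rho$, $\sum_x\|\sigma_t(x,x)\|_{L^2(\Q)}\leq e^{(2\gamma+4d)t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Without $H$, equation~(\ref{Linear}) is solved by multiplication with $\exp(\sqrt\gamma Y_x(t)-\gamma t)$. Expanding in powers of $H$ gives the path formula. The exponent of $e_\omega$ is Gaussian with mean $-\gamma t$ and variance $\gamma t$, and the paths from $y$ to $x$ have total mass $e^{tH}(x,y)$. This gives the convergence of the expansion and Part (1).

For a pure state, Part (1) with $q=4$ bounds the sum in Part (2) by $e^{2\gamma t}\|e^{tH}|\phi|\|^2$, and $\|H\|=2d$. Mixed states follow from the triangle inequality.
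\end{proof}

The next lemma is a quantitative form of the exterior power argument of~\cite{BFPP}. It uses that each $n_x$ has rank one.

\begin{lemma}\label{LemPurity}
Suppose that $S_0>0$. Then $\Delta_t=Z_t^2S_t$ is a strictly positive $\Q$-martingale. On the event $\int_0^\infty I_s\,ds=\infty$, $\PP_\rho$-almost surely,
\[
\limsup_{t\to\infty}\frac{\log S_t}{\int_0^tI_s\,ds}\leq-2\gamma.
\]
\end{lemma}

\begin{proof}
For self-adjoint trace class $\sigma$,
\[
2\Tr[\sigma\mcl(\sigma)]=2\gamma\Big(\sum_x\sigma(x,x)^2-\Tr[\sigma^2]\Big),\qquad\sum_x\Tr\big[\{n_x,\sigma\}^2\big]=2\sum_x\sigma(x,x)^2+2\Tr[\sigma^2].
\]
Thus $\Tr[\sigma_t^2]$ has drift $4\gamma\sum_x\sigma_t(x,x)^2$ under $\Q$, and so does $Z_t^2$. Their difference $\Delta_t$ satisfies
\[
d\Delta_t=2\sqrt\gamma\,\Delta_t\sum_xa_t(x)\,dY_x,\qquad a_t(x)=2\,\frac{(\rho_t-\rho_t^2)(x,x)}{S_t}.
\]
Since $a_t\geq0$ and $\sum_xa_t(x)=2$, this is a strictly positive martingale. Now compute $\log S_t=\log\Delta_t-2\log Z_t$ and substitute~(\ref{Record}):
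\[
\log\frac{S_t}{S_0}=2\sqrt\gamma\sum_x\int_0^t(a_s-2\mu_s)(x)\,dW_x-2\gamma A_t,\qquad A_t=\int_0^t\sum_x\big((a_s-\mu_s)^2+\mu_s^2\big)(x)\,ds.
\]
The martingale term has bracket at most $8\gamma A_t$, and $A_t\geq\int_0^tI_s\,ds$. Hence $A_t^{-1}\log S_t\to-2\gamma$ on the stated event.
\end{proof}

\section{The fiber decomposition}\label{SecFiber}

Let $X$ be the position operator. Let $g(P)$ be the Fourier multiplier with symbol $g$ on the torus $[-\pi,\pi]^d$, so that $e^{-\ii kX}g(P)e^{\ii kX}=g(P+k)$ and $H=2\sum_j\cos P_j$. Integrals over the torus are normalized to have total mass one, and $\langle g\rangle$ is the mean of $g$. Define
\[
[g]_k=e^{\ii kX/2}\,g(P)\,e^{\ii kX/2}.
\]
The diagonal part of $[g]_k$ is $\langle g\rangle e^{\ii kX}$. It follows that $\mcl^*([g]_k)=[\mcl_kg]_k$, where
\begin{equation}\label{FiberGen}
\mcl_kg=\ii v_kg+\gamma\big(\langle g\rangle-g\big),\qquad v_k(p)=-4\sum_j\sin(p_j)\sin(k_j/2).
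\end{equation}
The operator $\mcl_0$ generates the Markov process that resamples the momentum uniformly at rate $\gamma$. With $g_{t,k}=e^{t\mcl_k}1$,
\begin{equation}\label{FiberRel}
\Phi_t^*(e^{\ii kX})=[g_{t,k}]_k.
\end{equation}
For real $k$, $\|g_{t,k}\|_\infty\leq1$ because $\Phi_t^*$ is a contraction.

Let $\mca$ be the Wiener algebra, whose norm is the $\ell^1$ norm of the Fourier coefficients. For an integer $\ell\geq1$, define the blocks $\Lambda_z=\ell z+\{0,\dots,\ell-1\}^d$, $z\in\Z^d$. Below, $|k|$ is the Euclidean norm.

\begin{proposition}\label{PropSmall}
There are $k_0,C>0$, depending only on $d$ and $\gamma$, with the following properties.
\begin{enumerate}
\item For $k\in\C^d$ with $|k|\leq k_0$, there is an $\epsilon(k)=-D\,k\cdot k+O(|k|^3)$ such that for all $t\geq0$,
\[
\|g_{t,k}-e^{t\epsilon(k)}\|_{\mca}\leq C|k|\big(1+|e^{t\epsilon(k)}|\big).
\]
\item For real $k$ with $|k|\leq k_0$, $\|g_{t,k}\|_\mca\leq C$ and $\|g_{t,k}-1\|_\mca\leq C(|k|+t|k|^2)$.
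\item If $\ell\geq1/k_0$, $t\leq\ell^2$, and $\rho$ is supported in $\Lambda_z$, then $\bar\mu_t\{x:|x-\ell z|\geq s\ell\}\leq Ce^{-s}$ for $s\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $\mcl_k$ form an entire family of bounded operators on $\mca$. The spectrum of $\mcl_0$ is $\{0,-\gamma\}$, and $0$ is a simple eigenvalue with projection $\Pi_0g=\langle g\rangle$. By analytic perturbation theory~\cite{Kato}, for small $k$ there is a simple eigenvalue
\[
\epsilon(k)=\ii\langle v_k\rangle-\gamma^{-1}\langle v_k^2\rangle+O(|k|^3)=-2\gamma^{-1}k\cdot k+O(|k|^3),
\]
with projection $\Pi_k=\Pi_0+O(|k|)$. The remaining spectrum lies inside the circle of radius $\gamma/2$ around $-\gamma$. Integrating the resolvent over that circle bounds $e^{t\mcl_k}(1-\Pi_k)$ uniformly. Since $(1-\Pi_k)1=O(|k|)$, Part (1) follows. For small real $k$, $\textup{Re}\,\epsilon(k)\leq0$, which gives Part (2).

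For Part (3), take $z=0$. By Lem.~\ref{LemPaths}, $\bar\mu_t$ decays faster than any exponential. The identity $\Tr[e^{\ii kX}\bar\rho_t]=\Tr[[g_{t,k}]_k\rho]$ therefore extends analytically to $k\in\C^d$. For $k=\mp\ii e_j/\ell$, Part (1) gives $\|g_{t,k}\|_\infty\leq C$, so $\sum_xe^{\pm x_j/\ell}\bar\mu_t(x)\leq C$. Apply Markov's inequality.
\end{proof}

For weak monitoring I need all real $k$, with control as $\gamma\to0$. Put $U_t=e^{-\ii tH}$. With $J_0$ the Bessel function, define
\begin{gather*}
f_k(t)=e^{-\gamma t}\sum_xe^{\ii kx}|U_t(x,0)|^2=e^{-\gamma t}\langle e^{\ii tv_k}\rangle=e^{-\gamma t}\prod_jJ_0\big(4t\sin(k_j/2)\big),\\
b_{t,k}=\gamma\int_0^tf_k(u)\,g_{t-u,k}\,du,\qquad\theta(\gamma)=\int dk\ \gamma\int_0^\infty\|b_{t,k}\|_\infty^2\,dt.
\end{gather*}

\begin{lemma}\label{LemTheta}
If $d\geq3$, then $\theta(\gamma)\to0$ as $\gamma\to0$.
\end{lemma}

\begin{proof}
Let $r_k=\gamma\int_0^\infty|f_k(t)|dt$. The function $J_0$ is the characteristic function of an absolutely continuous law. Hence $J_0(s)\to0$ as $s\to\infty$, and $1-|J_0(s)|\geq c\min(s^2,1)$. For $k\neq0$ in the torus it follows that
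\[
\lim_{\gamma\to0}r_k=0,\qquad1-r_k\geq c\min\big(|k|^2/\gamma^2,1\big).
\]
With $m(t)=\langle g_{t,k}\rangle$, equation~(\ref{FiberGen}) gives
\[
g_{t,k}=e^{t(\ii v_k-\gamma)}+\gamma\int_0^te^{(t-s)(\ii v_k-\gamma)}m(s)\,ds.
\]
Taking the mean yields $m=f_k+\gamma f_k*m$, and therefore $\gamma\int_0^\infty|m|\leq r_k/(1-r_k)$. The same equation then gives $\gamma\int_0^\infty\|g_{t,k}\|_\infty dt\leq1/(1-r_k)$. Since $\|b_{t,k}\|_\infty\leq1$,
\[
\gamma\int_0^\infty\|b_{t,k}\|_\infty^2\,dt\leq\gamma\int_0^\infty\|b_{t,k}\|_\infty\,dt\leq\frac{r_k}{1-r_k}.
\]
For $\gamma\leq1$ the right side is at most $C(1+|k|^{-2})$, which is integrable when $d\geq3$. Dominated convergence finishes the proof.
\end{proof}

\section{Weak monitoring in dimension three and higher}\label{SecWeak}

\begin{proposition}\label{PropL2}
Let $d\geq3$. With the supremum taken over unit vectors $\phi\in\ell^2(\Z^d)$ and $T\geq0$,
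\[
\lim_{\gamma\to0}\ \sup_{\phi,T}\ \EQ\big(\|K_T\phi\|^2-1\big)^2=0.
\]
\end{proposition}

\begin{proof}
In this proof $C$ denotes absolute constants. For a random field $F_t(x)$, set
\[
\nn{F}^2=\gamma\int_0^T\sum_x\EQ|F_t(x)|^2\,dt.
\]
Let $q_t(x)=|\phi_t(x)|^2$ and $J=\nn q$, which is finite. By~(\ref{Sigma}), $\EQ(Z_T-1)^2=4J^2$.

\medskip\noindent(i). \emph{The free evolution.} Define
\[
\beta^2=\sup_{\|\psi\|=1}\gamma\int_0^\infty e^{-2\gamma t}\|U_t\psi\|_4^4\,dt.
\]
The kernel of $U_t$ is a product of Bessel functions, and $|J_n(s)|\leq|s|^{-1/3}$ for all integers $n$~\cite{Landau}. So $\kappa(t):=\sup_x|U_t(x,0)|$ is at most one and tends to zero. By interpolation, $U_t$ maps $\ell^{4/3}$ to $\ell^4$ with norm at most $\kappa(t)^{1/2}$.

Let $\mathcal T$ be the map $\psi\mapsto e^{-\gamma t/2}U_t\psi$ into $L^4(\R_+;\ell^4)$. The kernel of $\mathcal T\mathcal T^*$ is $e^{-\gamma(t+s)/2}U_{t-s}$. Young's inequality bounds $\|\mathcal T\mathcal T^*\|$ by the $L^2(\R)$ norm of $e^{-\gamma|t|/2}\kappa(t)^{1/2}$. Therefore
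\begin{equation}\label{Beta}
\beta^2\leq\gamma\int_\R e^{-\gamma|t|}\kappa(t)\,dt\longrightarrow0\qquad\text{as }\gamma\to0.
\end{equation}

\noindent(ii). \emph{The speckle.} For a bounded symbol $b$, the mild form of~(\ref{Linear}) reads
\[
(b(P)\phi_t)(x)=e^{-\gamma t/2}(U_tb(P)\phi)(x)+\sqrt\gamma\sum_y\int_0^te^{-\gamma(t-s)/2}(b(P)U_{t-s})(x,y)\,\phi_s(y)\,dY_y(s).
\]
For fixed $t$ and $x$, the last term is the final value of a martingale with bracket
\[
\mathcal R^b_t(x)=\gamma\int_0^te^{-\gamma u}\sum_y|(b(P)U_u)(x,y)|^2\,q_{t-u}(y)\,du.
\]
Burkholder's inequality for the fourth moment gives
\[
\nn{\,|b(P)\phi_\cdot|^2}\leq C\big(\beta\|b\|_\infty^2+\nn{\mathcal R^b}\big).
\]
The field $\mathcal R^b$ is a space-time convolution of $q$ with a positive kernel of mass $\langle|b|^2\rangle$. Thus $\nn{\mathcal R^b}\leq\|b\|_\infty^2J$. Writing $\mathcal R=\mathcal R^1$, I obtain
\begin{equation}\label{Speckle}
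J\leq C\big(\beta+\nn{\mathcal R}\big),\qquad\nn{\,|b(P)\phi_\cdot|^2}\leq C\|b\|_\infty^2(\beta+J).
\end{equation}

\noindent(iii). \emph{The smoothed density.} The spatial Fourier transform of $\mathcal R_t$ is
\[
\widehat{\mathcal R}_t(k)=\sum_xe^{\ii kx}\mathcal R_t(x)=\gamma\int_0^tf_k(u)\,\Tr[e^{\ii kX}\sigma_{t-u}]\,du.
\]
By~(\ref{Duhamel}), (\ref{FiberRel}), and the stochastic Fubini theorem,
\[
\widehat{\mathcal R}_t(k)=\Tr\big[[b_{t,k}]_k\,\rho\big]+\sqrt\gamma\sum_y\int_0^t\Tr\big[[b_{t-s,k}]_k\{n_y,\sigma_s\}\big]\,dY_y(s).
\]
For any symbol $b$, $[b]_k=e^{\ii kX}b(P+k/2)$ and $[b]_k^*=e^{-\ii kX}\bar b(P-k/2)$. Hence
\[
\big|\Tr\big[[b]_k\{n_y,\sigma_s\}\big]\big|\leq|\phi_s(y)|\Big(|(b(P+k/2)\phi_s)(y)|+|(\bar b(P-k/2)\phi_s)(y)|\Big).
\]
The Cauchy--Schwarz inequality and the second bound in~(\ref{Speckle}) imply
\[
\gamma\int_0^T\sum_y\EQ\big|\Tr\big[[b]_k\{n_y,\sigma_s\}\big]\big|^2ds\leq C\|b\|_\infty^2\,J(\beta+J).
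\]
Apply the It\^o isometry to $\widehat{\mathcal R}_t(k)$, integrate over $t\leq T$, and use the last bound with $b=b_{u,k}$ for each fixed $u=t-s$. Integrating over $k$ with Plancherel's theorem gives
\[
\nn{\mathcal R}^2\leq\theta(\gamma)\big(1+CJ(\beta+J)\big).
\]
Together with the first bound in~(\ref{Speckle}), this shows that $J^2\leq C(\beta^2+\theta(\gamma))$ once $\theta(\gamma)$ is below an absolute constant. The proposition follows from~(\ref{Beta}) and Lem.~\ref{LemTheta}.
\end{proof}

\section{Locating the particle in dimensions one and two}\label{SecTest}

The following proposition says that the record up to time $\ell^2$ distinguishes between states in distant blocks of side $\ell$.

\begin{proposition}\label{PropTest}
Let $d\leq2$, $\gamma>0$, and $\delta>0$. There are integers $\ell\geq1/k_0$ and $N$ such that, for $T=\ell^2$,
\[
\EQ\sqrt{Z_T^\rho Z_T^{\rho'}}\leq\delta
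\]
whenever $\rho$ and $\rho'$ are supported in blocks $\Lambda_z$ and $\Lambda_{z'}$ with $|z-z'|>N$.
\end{proposition}

\begin{proof}
Take $z=0$. For any event $A\in\mcf_T$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Hell}
\EQ\sqrt{Z_T^\rho Z_T^{\rho'}}\leq\PP_\rho(A^c)^{\frac12}+\PP_{\rho'}(A)^{\frac12}.
\end{equation}
I will construct an event that makes both terms small.

\medskip\noindent(i). \emph{The statistic.} By Part (2) of Prop.~\ref{PropSmall}, there is an $a\in(0,1)$ such that $\|g_{u,k}-1\|_\infty\leq\frac14$ for $k$ in the ball $\mathcal B_u=\{|k|\leq a(1+u)^{-1/2}\}$. Define the real kernel
\[
V_u(x)=\int_{\mathcal B_u}e^{\ii kx}\,dk,\qquad\nu(u)=V_u(0)=\sum_xV_u(x)^2\leq1.
\]
For an integer $L$, put
\[
w(t)=\int_0^t\nu(u)\,du,\qquad G=\frac1L\int_0^Lw(t)\,dt.
\]
The function $\nu(u)$ is a constant multiple of $(1+u)^{-d/2}$. Since $d\leq2$, $G\to\infty$ as $L\to\infty$, and I assume $G\geq1$.

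Let $\ell$ be a multiple of $L$, let $R\geq1$ be an integer, and let $B=\{x:|x|<R\ell\}$. Then $|B|\leq4R^2T$. Divide $[0,T]$ into windows $[jL,(j+1)L)$. For $t$ in the $j$th window, define
\[
h_x(t)=\sum_y\int_{jL}^tV_{t-s}(x-y)\,dY_y(s).
\]
The statistic and the event are
\[
\Xi=\sum_{x\in B}\int_0^Th_x(t)\,dY_x(t),\qquad A=\{\Xi\geq\gamma TG/2\}.
\]
Below, $C$ depends only on $d$ and $\gamma$, while $C_L$ may also depend on $L$.

\medskip\noindent(ii). \emph{Bounds valid for every initial state.} By~(\ref{Record}), $\Xi=\Xi'+2\sqrt\gamma\sum_j\eta_j$, where
\[
\Xi'=\sum_{x\in B}\int_0^Th_x(t)\,dW_x(t),\qquad\eta_j=\int_{jL}^{(j+1)L}\sum_{x\in B}h_x(t)\mu_t(x)\,dt.
\]
Also by~(\ref{Record}), $h_x(t)$ is the sum of a centered Gaussian variable with variance $w(t-jL)$ and the term $2\sqrt\gamma\int_{jL}^t(V_{t-s}*\mu_s)(x)ds$. The latter has $\ell^2$ norm at most $2\sqrt\gamma L$ in $x$. Hence
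\begin{equation}\label{XiPrime}
\E_\rho(\Xi')^2\leq2|B|TG+8\gamma L^2T.
\end{equation}
For $t<L$, the variable $h_x(t)$ is Gaussian under $\Q$ with variance at most $L$. By Part (2) of Lem.~\ref{LemPaths},
\begin{equation}\label{Crude}
\E_\rho\sum_xh_x(t)^2\mu_t(x)=\sum_x\EQ\big[h_x(t)^2\sigma_t(x,x)\big]\leq C_L.
\end{equation}
The Markov property extends the bound~(\ref{Crude}) to all windows. In particular, $\E_\rho\eta_j^2\leq C_L$. With $\bar\eta_j=\E_\rho[\eta_j|\mcf_{jL}]$, orthogonality of martingale increments gives
\begin{equation}\label{Fluct}
\E_\rho\Big(\sum_j(\eta_j-\bar\eta_j)\Big)^2\leq C_LT.
\end{equation}

\noindent(iii). \emph{The signal.} Let $t<L$, and let $\rho$ still be arbitrary. Pair the definition of $h_x(t)$ with~(\ref{Duhamel}) for $F=n_x$, using the It\^o isometry. Inserting the Fourier representation of $V$ gives
\begin{align*}
\E_\rho\sum_{x\in B}h_x(t)\mu_t(x)&=\sqrt\gamma\int_0^tds\sum_{x\in B}\sum_yV_{t-s}(x-y)\,\Tr\big[\Phi^*_{t-s}(n_x)\{n_y,\bar\rho_s\}\big]\\
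&=\sqrt\gamma\int_0^tds\int_{\mathcal B_{t-s}}dk\ \Tr\big[\Phi^*_{t-s}(1_Be^{\ii kX})\{e^{-\ii kX},\bar\rho_s\}\big].
\end{align*}
Write $1_B=1-1_{B^c}$. By~(\ref{FiberRel}) and the choice of $\mathcal B_u$, the operator $\Phi^*_{t-s}(e^{\ii kX})$ is within $\frac14$ of $e^{\ii kX}$ in norm. Its contribution to the trace is therefore within $\frac12$ of $2$.

For $F=1_{B^c}e^{\ii kX}$, one has $F^*F=FF^*=1_{B^c}$. The unital completely positive map $\Phi^*_u$ satisfies $\Phi_u^*(F)^*\Phi_u^*(F)\leq\Phi_u^*(F^*F)$, and likewise with $F$ and $F^*$ exchanged. By Cauchy--Schwarz in the state $\bar\rho_s$, the contribution of $F$ has modulus at most
\[
2\,\bar\mu_t(B^c)^{\frac12}\leq\tfrac12+2\bar\mu_t(B^c).
\]
Consequently,
\[
\E_\rho\sum_{x\in B}h_x(t)\mu_t(x)\geq\sqrt\gamma\,w(t)\big(1-2\bar\mu_t(B^c)\big).
\]
By the Markov property, $\bar\eta_j\geq\sqrt\gamma(LG-2\zeta_j)$, where
\[
\zeta_j=\int_{jL}^{(j+1)L}w(t-jL)\,\E_\rho[\mu_t(B^c)|\mcf_{jL}]\,dt\geq0.
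\]

\noindent(iv). \emph{The two errors.} Let $\rho$ be supported in $\Lambda_0$. Part (3) of Prop.~\ref{PropSmall} gives $\E_\rho\sum_j\zeta_j\leq Ce^{-R}TG$. Outside an event of probability $Ce^{-R}$, then, $\sum_j\zeta_j\leq TG/4$ and $2\sqrt\gamma\sum_j\bar\eta_j\geq\gamma TG$. Chebyshev's inequality with~(\ref{XiPrime}) and~(\ref{Fluct}) yields
\[
\PP_\rho(A^c)\leq C\big(e^{-R}+R^2/G+C_L/T\big).
\]
Let $\rho'$ be supported in $\Lambda_{z'}$ with $|z'|>N>R$. For this state $\bar\mu_t(B)\leq Ce^{-(N-R)}$ when $t\leq T$. By Cauchy--Schwarz and~(\ref{Crude}), $\E_{\rho'}|\sum_j\eta_j|\leq C_LTe^{-(N-R)/2}$. With~(\ref{XiPrime}) this gives
\[
\PP_{\rho'}(A)\leq C\big(R^2/G+C_L/T+C_Le^{-(N-R)/2}\big).
\]
Choose $R$ large, then $L$, and then $\ell$ and $N$. Both probabilities in~(\ref{Hell}) become as small as desired.
\end{proof}

\section{A Lyapunov function for the width}\label{SecLyap}

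Fix a block size $\ell$ and a number $\lambda>0$, and let $\chi_z$ be the projection onto $\Lambda_z$. For a state $\rho$ with position distribution $\mu$, define
\[
\mcv(\rho)=\sum_{z,z'}e^{\lambda|z-z'|}\sqrt{\mu(\Lambda_z)\mu(\Lambda_{z'})}.
\]

\begin{proposition}\label{PropLyap}
Suppose that $d\leq2$ or $\gamma>4d$. Then there are $\ell,\lambda,T,C_0,C_1$ such that for every $\rho$,
\[
\E_\rho\mcv(\rho_T)\leq\tfrac12\mcv(\rho)+C_1,\qquad\sup_{t\leq T}\E_\rho\mcv(\rho_t)\leq C_0\mcv(\rho).
\]
\end{proposition}

\begin{proof}
Define
\[
\Gamma_t(z,z')=\sup_{\psi,\psi'}\ \sum_{y,y'}e^{\lambda(|y-z|+|y'-z'|)}\,\EQ\big[\|\chi_yK_t\psi\|\,\|\chi_{y'}K_t\psi'\|\big].
\]
The supremum is over unit vectors in $\ell^2(\Z^d;\mathcal K)$ supported in $\Lambda_z$ and $\Lambda_{z'}$, respectively. The density $Z_t$ cancels the normalization of $\mu_t$ in $\mcv(\rho_t)$. Decomposing $\phi=\sum_z\chi_z\phi$ and using the triangle inequality therefore gives
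\begin{align*}
\E_\rho\mcv(\rho_t)&=\sum_{y,y'}e^{\lambda|y-y'|}\,\EQ\big[\|\chi_y\phi_t\|\,\|\chi_{y'}\phi_t\|\big]\\
&\leq\sum_{z,z'}e^{\lambda|z-z'|}\,\Gamma_t(z,z')\,\|\chi_z\phi\|\,\|\chi_{z'}\phi\|.
\end{align*}
For each $y$, $\sum_z\|\chi_z\phi\|\,\|\chi_{z+y}\phi\|\leq1$. The proposition thus holds with $C_1=C_0e^{\lambda N}(2N+1)^d$, provided that
\begin{equation}\label{Crit}
\Gamma_t(z,z')\leq C_0\ \text{ for all $z,z'$ and $t\leq T$},\qquad\Gamma_T(z,z')\leq\tfrac12\ \text{ for }|z-z'|>N.
\end{equation}

\noindent\emph{The case $d\leq2$.} Take $\lambda=\frac14$, and take $\ell,N,T$ from Prop.~\ref{PropTest} for a $\delta$ to be chosen. By Cauchy--Schwarz and Part (3) of Prop.~\ref{PropSmall}, the expectation in $\Gamma_t$ is at most $Ce^{-(|y-z|+|y'-z'|)/2}$, with $C$ independent of $\ell$. This gives the first condition in~(\ref{Crit}). If $t=T$ and $|z-z'|>N$, the expectation is also at most $\delta$. By dominated convergence, the second condition holds for small enough $\delta$.

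\medskip\noindent\emph{The case $\gamma>4d$.} Take $\ell=1$, and choose $\lambda>0$ with $4de^\lambda<\gamma$. Use the path formula of Lem.~\ref{LemPaths} for both factors. One always has $\EQ[e_\omega e_{\omega'}]\leq1$. If the paths visit disjoint sets of sites, their weights are independent and $\EQ[e_\omega e_{\omega'}]=e^{-\gamma t}$. Otherwise they make at least $|z-z'|$ jumps in total. The pairs with $n$ jumps in total have mass $(4dt)^n/n!$, so
\[
\Gamma_t(z,z')\leq e^{(4de^\lambda-\gamma)t}+\sum_{n\geq|z-z'|}\frac{(4de^\lambda t)^n}{n!}.
\]
Choosing $T$ large and then $N$ large gives~(\ref{Crit}).
\end{proof}

\section{Proof of the main results}\label{SecProof}

For $\psi,\psi'\in\ell^2(\Z^d)$, let $\mathsf G_t$ be the Gram matrix of $K_t\psi$ and $K_t\psi'$. Its entries are $\Q$-martingales. They converge $\Q$-almost surely, by polarization and the convergence of positive martingales. If $\psi,\psi'$ are orthonormal eigenvectors of $\rho$ with eigenvalues $\alpha_1,\alpha_2>0$, then expanding $\Delta_t=Z_t^2-\Tr[\sigma_t^2]$ over the eigenvectors of $\rho$ gives
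\begin{equation}\label{Gram}
\Delta_t\geq2\alpha_1\alpha_2\det\mathsf G_t,
\end{equation}
with equality when $\rho$ has rank two.

\begin{proof}[Proof of Thm.~\ref{ThmDich}]\text{ }

\noindent(i). \emph{The zero--one law.} By~(\ref{LogZ}), $\PP_\rho$-almost surely, $Z_t$ has a finite positive limit if $\int_0^\infty I_t\,dt<\infty$ and tends to infinity otherwise. The Lebesgue decomposition for locally absolutely continuous measures~\cite[Sec.~4.3]{Durrett} states that
\[
\PP_\rho(A)=\EQ[Z_\infty;A]+\PP_\rho\big(A\cap\{\limsup Z_t=\infty\}\big).
\]
Hence $\alpha(\rho):=\PP_\rho(\int_0^\infty I_t\,dt<\infty)=\EQ Z^\rho_\infty$ is the mass of the absolutely continuous part of $\PP_\rho$.

The function $\alpha$ is affine and takes values in $[0,1]$, so $\alpha(\rho)=\Tr[F\rho]$ for a bounded operator $F$. By translation invariance, $F=a(P)$ for a bounded symbol $a$. The Markov property gives $\alpha(\rho)=\E_\rho\alpha(\rho_T)$, that is, $\Phi_T^*(F)=F$. In the fiber $k=0$ this reads
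\[
a=e^{-\gamma T}a+(1-e^{-\gamma T})\langle a\rangle.
\]
So $\alpha$ is a constant. The conditional probability of $\int_0^\infty I_t\,dt<\infty$ given $\mcf_T$ equals this constant for every $T$. By L\'evy's zero--one law, $\alpha$ is $0$ or $1$.

If $\alpha=0$, then (L) holds, with $S_t\to0$ by Lem.~\ref{LemPurity}. Assume from now on that $\alpha=1$, so that $\PP_\rho=Z_\infty\Q$.

\medskip\noindent(ii). \emph{The Gaussian profile.} Fix $\xi\in\R^d$, and let $k=t^{-1/2}\xi$ with $t$ large. Put $F_s=[g_{t-s,k}]_k$ and $\widetilde F_s=F_s-\Tr[F_s\rho_s]$. From~(\ref{SME}) and~(\ref{FiberRel}),
\begin{equation}\label{Char}
\sum_xe^{\ii kx}\mu_t(x)=\Tr[F_0\rho]+\sqrt\gamma\sum_y\int_0^t\Big((\widetilde F_s\rho_s)(y,y)+(\rho_s\widetilde F_s)(y,y)\Big)dW_y(s).
\end{equation}
Fix $s$ and let $t\to\infty$. By Part (1) of Prop.~\ref{PropSmall}, $F_s$ and $F_s^*$ converge strongly to the scalar $e^{-D|\xi|^2}$. Thus $\Tr[F_0\rho]\to e^{-D|\xi|^2}$. Moreover, $\widetilde F_s\rho_s$ and $\rho_s\widetilde F_s$ tend to zero in Hilbert--Schmidt norm, so the integrand in~(\ref{Char}) tends to zero in $\ell^2$ for each $s$.

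By Part (2) of the same proposition, $|\widetilde F_s(x,y)|$ is dominated by a convolution kernel of bounded $\ell^1$ norm. Since $|\rho_s(x,y)|\leq\sqrt{\mu_s(x)\mu_s(y)}$, the inequalities of H\"older and Young give
\[
\sum_y\Big(|(\widetilde F_s\rho_s)(y,y)|^2+|(\rho_s\widetilde F_s)(y,y)|^2\Big)\leq C\|\sqrt{\mu_s}\|_4^4=CI_s.
\]
The right side is almost surely integrable over $s\geq0$. By dominated convergence, the bracket of the stochastic integral in~(\ref{Char}) tends to zero almost surely. The integral therefore tends to zero in probability.

So the rescaled characteristic function converges in probability to $e^{-D|\xi|^2}$ for each $\xi$. By Fubini's theorem, every sequence of times has a subsequence along which, almost surely, it converges for almost every $\xi$. This implies weak convergence along the subsequence, and~(\ref{CLT}) follows.

\medskip\noindent(iii). \emph{A state that does not purify.} Take $\psi=\delta_0$ and $\psi'=\delta_y$. Let $Z^0_t,Z^y_t$ be the diagonal entries of $\mathsf G_t$, and let $M^y_t$ be the off-diagonal entry. Since $\EQ Z^0_\infty=1$, the event $Z^0_\infty>\frac12$ has $\Q$-probability $\pi_0>0$. Spatial shifts are mixing for $\Q$, so
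\[
\Q\big(Z^0_\infty>\tfrac12,\ Z^y_\infty>\tfrac12\big)\longrightarrow\pi_0^2\qquad\text{as }|y|\to\infty.
\]
Put $u^y(t,x)=2\sqrt\gamma\,|K_t(x,y)|^2$. Its squared norm in $L^2(\R_+\times\Z^d)$ is the total bracket of $Z^y$, which is finite $\Q$-almost surely. The total bracket of $M^y$ is the inner product of $u^0$ and $u^y$. Since $u^y$ has the law of $u^0$ translated by $y$, this inner product tends to zero in probability as $|y|\to\infty$. Hence so does $M^y_\infty$.

For large $|y|$, then, $\det\mathsf G_\infty>0$ with positive $\Q$-probability. Take $\rho=\frac12(n_0+n_y)$. On this event $Z^\rho_\infty>0$, so the event has positive $\PP_\rho$-probability. By~(\ref{Gram}), $S_t=\Delta_t/Z_t^2$ has a positive limit there.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ThmMain}]\text{ }

\noindent Part (1):\\
For small $\gamma$, Prop.~\ref{PropL2} shows that $Z_t$ is bounded in $L^2(\Q)$ for pure initial states. Hence $\EQ Z_\infty=1$, and (D) holds.

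By the same proposition and polarization, $\EQ\|\mathsf G_\infty-1\|^2\leq\frac12$ for every orthonormal pair $\psi,\psi'$, once $\gamma$ is small enough. Thus $\Q(\det\mathsf G_\infty>0)\geq\frac12$. A change of basis extends this bound to all linearly independent pairs. By Lem.~\ref{LemPurity} and the equality case of~(\ref{Gram}), $K_T\psi$ and $K_T\psi'$ remain linearly independent at every finite time. The Markov property gives
\[
\Q(\det\mathsf G_\infty>0\,|\,\mcf_T)\geq\tfrac12\qquad\text{for all }T.
\]
By L\'evy's zero--one law, $\det\mathsf G_\infty>0$ almost surely under $\Q$, and hence under $\PP_\rho$. Any $\rho$ with $S_0>0$ has two positive eigenvalues, so~(\ref{Gram}) gives $\lim S_t>0$ almost surely.

\medskip\noindent Part (2):\\
First let $\rho$ have finite support. Iterating Prop.~\ref{PropLyap} gives $\sup_t\E_\rho\mcv(\rho_t)<\infty$. By Cauchy--Schwarz within each block,
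\[
\sum_{x,y}e^{\lambda|x-y|/\ell}\sqrt{\mu_t(x)\mu_t(y)}\leq e^\lambda\ell^d\,\mcv(\rho_t).
\]
This proves~(\ref{Width}) for $c\leq\lambda/\ell$.

Fix $s\in[0,T)$, and put $u_n=\mcv(\rho_{s+nT})^{1/2}$. These variables are bounded in $L^2(\PP_\rho)$, and Jensen's inequality gives
\[
\E_\rho[u_{n+1}|\mcf_{s+nT}]\leq2^{-\frac12}u_n+C_1^{\frac12}.
\]
The strong law for the martingale differences $u_{n+1}-\E_\rho[u_{n+1}|\mcf_{s+nT}]$ then yields
\[
\limsup_{n\to\infty}\frac1n\sum_{j<n}u_j\leq4C_1^{\frac12}\qquad\text{almost surely.}
\]
By H\"older's inequality, $I_t\geq(\sum_x\sqrt{\mu_t(x)})^{-2}\geq\ell^{-d}\mcv(\rho_t)^{-1}$. Convexity of $u\mapsto u^{-2}$ implies
\[
\liminf_{n\to\infty}\frac1n\sum_{j<n}I_{s+jT}\geq\frac1{16C_1\ell^d}.
\]
Integrate over $s$ and apply Fatou's lemma. This gives the first bound in~(\ref{Rates}), with $c=\min(\lambda/\ell,(16C_1\ell^d)^{-1})$.

Now let $\rho$ be arbitrary. By~(\ref{LogZ}), $\log Z_t^\rho=2\gamma\int_0^tI_s\,ds+o(t)$ almost surely under $\PP_\rho$. So the first bound in~(\ref{Rates}) is equivalent to $\PP_\rho(A_\rho)=1$, where
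\[
A_\rho=\Big\{\liminf_{n\to\infty}n^{-1}\log Z^\rho_n\geq2\gamma c\Big\}.
\]
Let $\phi'$ be a finitely supported unit vector close to $\phi$, and let $\rho'$ be its reduced state. Since $\EQ\|K_t(\phi-\phi')\|^2=\|\phi-\phi'\|^2$, one has $\EQ|Z_t^\rho-Z_t^{\rho'}|\leq2\|\phi-\phi'\|$ for all $t$. Therefore $\PP_\rho(A_{\rho'})\geq1-2\|\phi-\phi'\|$.

The ratio $Z_n^{\rho'}/Z_n^\rho$ is a positive $\PP_\rho$-martingale, and so it is almost surely bounded. It follows that $A_{\rho'}\subset A_\rho$ up to a $\PP_\rho$-null set. Letting $\phi'\to\phi$ gives $\PP_\rho(A_\rho)=1$. In particular (L) holds, and Lem.~\ref{LemPurity} gives the second bound in~(\ref{Rates}).
\end{proof}

\end{document}
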